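\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\la}{\mathsf b}
\newcommand{\Imun}{\mathsf i}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bC}{\mathbb C}
\newcommand{\bA}{\mathbb A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\ML}{\mathcal{ML}}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Quantum Teichm\"uller theory and the Haagerup property]{Strongly coupled quantum Teichm\"uller theory and the Haagerup property of braid groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the braid groups have the Haagerup property. So do the mapping class groups of punctured spheres and of the closed surface of genus two, and the automorphism group of the free group of rank two. The proof uses the unitary representations underlying the Teichm\"uller TQFT in the strongly coupled range $|\la|=1$. Their direct integral over $\la$ is shown to be mixing, by a uniform estimate for quantum length operators and analytic continuation to the semiclassical regime $\la\to0$. As $\la\to\Imun$, the representations approach the action on the complex character variety, where the trivial local system supplies almost invariant vectors.
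\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A topological quantum field theory in dimension $2+1$ represents mapping class groups on the state spaces of surfaces, and one can hope to learn about the groups from these representations. For the Teichm\"uller TQFT of Andersen and Kashaev \cite{AK1,AK2}, the representations are those of quantum Teichm\"uller theory \cite{K1,CF}. They are unitary for every positive value of $\hbar=(\la+\la^{-1})^{-2}$. The range $\hbar\le1/4$, where $\la$ is real, quantizes hyperbolic geometry. In the range $\hbar>1/4$ the parameter $\la$ lies on the unit circle, and much less is known.

In this paper we use the second range to settle a question in group theory. A countable group has the \emph{Haagerup property} if it has a unitary representation which has almost invariant vectors and is \emph{mixing}, meaning that all matrix coefficients vanish at infinity. Equivalently, the group acts properly by affine isometries on a Hilbert space \cite{CCJJV}. We prove the following.
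\begin{enumerate}
\renewcommand{\labelenumi}{(\alph{enumi})}
\item \emph{Length operators.} The quantum length of a curve differs from a quantization of its intersection function by an error which is at most linear in the size of the curve (Theorem~\ref{thm:length}).
\item \emph{Mixing.} For a punctured sphere, the representations with $|\la|=1$ are mixing after integration over $\la$ (Theorem~\ref{thm:mixing}).
\item \emph{Almost invariance.} They acquire projectively almost invariant vectors as $\hbar\to\infty$ (Theorem~\ref{thm:almost}). Together with (b), this gives the Haagerup property (Theorem~\ref{thm:main}).
\end{enumerate}

\subsection{Setting and notation}
Let $S$ be a sphere with at least four punctures, and let $G$ be its pure mapping class group. We call $\la$ \emph{unitary} if $\Re\la>0$ and either $\la\in\bR$ or $|\la|=1$. Put
\[
\bA=\{e^{\Imun\vartheta}:0<\vartheta<\pi/2\},
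\]
with its arc length measure. For unitary $\la$, let $U_\la$ be the projective unitary representation of $G$ on the quantum Teichm\"uller space of $S$, all punctures being cusps. Its definition is recalled in Section~\ref{sec:def}. Conjugation on Hilbert--Schmidt operators gives a true unitary representation $U_\la\otimes\bar U_\la$.

\subsection{Main results}

\begin{theorem}\label{thm:main}
Every braid group $B_n$ has the Haagerup property. So do the mapping class groups of all punctured spheres, the mapping class group of the closed surface of genus two, and $\operatorname{Aut}(F_2)$.
\end{theorem}

The representation which proves this is
\begin{equation}\label{eq:Pi}
\Pi=\int_{\bA}^{\oplus}U_\la\otimes\bar U_\la\,d\la .
\end{equation}

\begin{theorem}\label{thm:mixing}
Every sequence of distinct elements of $G$ has a subsequence $(g_n)$ such that $U_\la(g_n)\to0$ weakly for almost every $\la\in\bA$. In particular, $\Pi$ is mixing.
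\end{theorem}

\begin{theorem}\label{thm:almost}
If $S$ has at least five punctures, then $\Pi$ has almost invariant vectors.
\end{theorem}

We do not assert that $U_\la$ is mixing for a prescribed $\la\in\bA$, and we obtain no rate of decay. Genus zero is used in Theorem~\ref{thm:mixing} to ensure that every curve has punctures on both sides.

\subsection{Relation to earlier work}
The Haagerup property originates in \cite{Haa}, which established it for free groups. It follows for $B_3$, which is virtually $F_2\times\bZ$. The question for braid groups appears among the open problems in \cite[Chapter~7]{CCJJV}, and to our knowledge it was not answered for any $n\ge4$. The usual method, a proper action on a CAT(0) cube complex, is obstructed for these groups in the cocompact case \cite{Hae}. The idea of finding almost invariant vectors in quantum representations of mapping class groups is due to Andersen \cite{And}, who used the compact theory and addressed property~(T).

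We rely on the pentagon identity \cite{FKV}, on the spectral theory of the Dehn twist \cite{K2,TF}, and on the idea of cutting along curves from Teschner's modular functor \cite{Tes}. The link between $|\la|=1$ and complex Chern--Simons theory at level one is discussed in \cite{AK3,Dim}. In Section~\ref{sec:limit} it takes the form of a limit in which the angle variables of the Weil--Gel'fand--Zak torus, which is central to \cite{AK2}, become the arguments of complex cross-ratios. Our estimates use the phase-space decay of Fourier integral operators, as in \cite{CNR}. Lemma~\ref{lem:geom}(i) is a form of a theorem of Bell \cite{Bell}.

The classical limit alone cannot be expected to give Theorem~\ref{thm:main}, because actions on complex character varieties can be locally non-discrete \cite{RR}. Mixing holds before the limit is taken.

\subsection{Proof outline and notation}
Section~\ref{sec:top} associates with a divergent sequence of mapping classes a subsurface and a pair of laminations. Sections~\ref{sec:def} and~\ref{sec:cut} show that, at large scale, quantum states move as laminations do. A matrix coefficient can then fail to decay only if some state stays trapped along a cobounded Teichm\"uller ray. Section~\ref{sec:trap} shows that trapping is an analytic Fredholm condition in $\la$ which fails near $\la=0$. Theorem~\ref{thm:mixing} is proved in Section~\ref{sec:mix}, and Theorems~\ref{thm:almost} and~\ref{thm:main} in Section~\ref{sec:limit}.

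Curves are simple, closed and non-peripheral, and $\iota$ is the intersection number. Unless stated otherwise, constants $C,c>0$ depend only on $S$ and $\la$.

\section{Topological preliminaries}\label{sec:top}

\subsection{Shear coordinates}
A \emph{surface} $\Sigma$ will be a finite disjoint union of oriented spheres, each with at least three punctures. Triangulations are ideal and may have self-folded triangles. For edges $e,k$ of a triangulation $\tau$, let $n_{ek}$ be the number of corners at which $e$ precedes $k$ in the cyclic order of the sides of a triangle. Put $E_{ek}=n_{ek}-n_{ke}$. If $\varphi(x)-\varphi(-x)=x$, the flip at $k$ acts on $\bR^\tau$ by
\begin{equation}\label{eq:flip}
x_k'=-x_k,\qquad x_e'=x_e+n_{ke}x_k+E_{ek}\varphi(x_k)\quad(e\ne k).
\end{equation}
For every puncture $v$ it preserves $P_v=-\frac12\sum x_e$, where the sum is over the half-edges at $v$.

We use two classical instances \cite{FG1}. For $\varphi(x)=\log(1+e^x)$, these are the shear coordinates of hyperbolic structures with cusps or geodesic boundary. For $\varphi(x)=x_+=\max(x,0)$, they are the shear coordinates on the space $\cM(\Sigma)$ of measured laminations which may spiral into the punctures. The compactly supported laminations form the subspace $\ML(\Sigma)=\{P=0\}$. We call the Euclidean norm $|z|_\tau$ the \emph{size} of $z$, and write $\Lip_\tau$ for Lipschitz constants in these coordinates.

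For $\mu\in\ML(\Sigma)$, let $\iota_\mu=\iota(\cdot,\mu)$, and let $L_\mu$ be the hyperbolic length of $\mu$. As functions on $\bR^\tau$ they satisfy
\begin{equation}\label{eq:lip}
\Lip_\tau\iota_\mu+\Lip_\tau L_\mu+\sup|L_\mu-\iota_\mu|\le C|\mu|_\tau .
\end{equation}
For curves this follows from the cosine formula for the derivative of length, and from the expression of the trace as a positive Laurent polynomial whose tropicalization is $\iota_\mu/2$. The general case follows by continuity. If $\mu_-,\mu_+$ fill a connected $\Sigma$, then $\iota_{\mu_-}+\iota_{\mu_+}$ is bounded below on $\cM(\Sigma)$ by a positive multiple of $|z|_\tau$.

\subsection{Annuli and cutting}
A triangulation is \emph{annular} about a curve $\delta$ if it contains two triangles $(c,r,l)$ and $(c',r,l)$ forming an annulus with core $\delta$. Such triangulations exist in genus zero. Put
\[
p=-\tfrac12(x_l+x_r),\qquad q=x_r,
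\]
and let $w$ denote the coordinates $x_c-p$, $x_{c'}-p$, and $x_e$ for the edges $e$ outside the annulus. The flip at $r$ realizes a Dehn twist $T_\delta$. It fixes $w$ and sends $(p,q)$ to $(p+\varphi(q),\,q-2p-2\varphi(q))$.

On laminations, $\iota(z,\delta)=2\max(|p|,p+q)$. Define a map $\varpi(P,\theta)=(p,q)$ as follows. For $P\ge0$, let $p$ be the point of $[-P,P]$ closest to $P-\theta$, and let $q=\min(\theta,4P-\theta)$. Extend it by $\varpi(-P,4|P|-\theta)=\varpi(P,\theta)$. This map is piecewise linear, locally area preserving, and two-to-one almost everywhere. One has
\[
\iota(z,\delta)=2|P|,\qquad |\theta|\le|q|+8|P|,
\]
and the twist becomes $\theta\mapsto\theta-2P$.

Cutting along $\delta$ gives a surface $\Sigma_\delta$ with two new punctures, and the two triangles become self-folded. The restricted lamination $\res z$ has the coordinates $w$, with $|P|$ added on $c$ and $c'$, and the coordinate $-2|P|$ on the two folded edges. We also write $\res$ for restriction to a component $Y$ of the surface $\Sigma_\Gamma$ cut along a multicurve $\Gamma$.

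The following untwisting will be used twice. Suppose that $\beta_n$ are curves, that $c_n\to0$, and that $c_n\res\beta_n\to t\delta+\mu'$, where $t>0$ and $\mu'\in\ML(Y)$ is disjoint from $\delta$. Then $m_n=\iota(\beta_n,\delta)>0$ for large $n$, and $c_nm_n\to0$. Reducing $\theta$ modulo $2P$ gives integers $k_n$ with
\begin{equation}\label{eq:untwist}
c_nm_n|k_n|\to t,\qquad c_n\res T_\delta^{k_n}\beta_n\to\mu' .
\end{equation}
Recall also that a lamination without closed leaves has arbitrarily small size in suitable triangulations, as one sees by splitting a train track which carries it.

For a triangulation $\sigma$ of a component $Y$ of $S_\Gamma$ and a curve $\beta$ in $S$, put
\[
K_\sigma(\beta)=\iota(\beta,\Gamma)+|\res\beta|_\sigma .
\]
Fix $C_0$ so that the curves of size at most $C_0$ in any such $\sigma$ fill $Y$, unless $Y$ has only three punctures. We say that a triangulation $\tau$ of $S$ is \emph{close} to $\sigma$ if these curves and the curves of $\Gamma$ have size at most $C_1$ in $\tau$. Here $C_1$ is a large constant depending only on $S$. Up to $G$ there are finitely many such configurations $(\tau,\Gamma,\sigma)$.

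\begin{lemma}\label{lem:geom}
\begin{enumerate}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}
\item If $\gamma$ is a curve with $|\gamma|_\tau>C$, its size can be halved by at most $C$ moves, each a flip or a power of the twist in an annular triangulation. All intermediate sizes are at most $C|\gamma|_\tau$.
\item If $K_\sigma(\beta)>0$, there is a $\tau$ close to $\sigma$ with $|\beta|_\tau\le CK_\sigma(\beta)$.
\item If $\sigma$ is annular about $\delta$, then for $z\in\ML(S)$,
\[
\iota(z,\beta)\ge\iota(\beta,\delta)\,|q(\res z)|-CK_\sigma(\beta)\,\iota(z,\delta).
\]
\item If $z_n,\mu_n\in\ML(S)$, $\res z_n\to z$ and $\res\mu_n\to\mu\in\ML(Y)$, then $\liminf\iota(z_n,\mu_n)\ge\iota_\mu(z)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Otherwise, as there are finitely many orbits of triangulations, we can fix $\tau$ and find curves $\gamma_n$ for which the claim fails with $C=n$, and such that $\gamma_n/|\gamma_n|_\tau$ converges. For each closed leaf of the limit in turn, pass by flips to an annular triangulation and apply \eqref{eq:untwist}. The new limit has no closed leaves, so finitely many flips make its size less than $1/2$. The number of moves and the normalized sizes are bounded along the sequence, a contradiction.

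(ii) Outside $Y$, the curve $\beta$ consists of at most $\iota(\beta,\Gamma)$ arcs, in boundedly many parallel classes. Hence each other component of $S_\Gamma$ has a triangulation in which these arcs have size $O(\iota(\beta,\Gamma))$. Reglue, and twist about each curve of $\Gamma$ so that the strands of $\beta$ wind about it a bounded number of times.

(iii) The strands of $z$ across $\delta$ have a common winding number $t_z$, up to a bounded error, and $|q|=\iota(z,\delta)(|t_z|+O(1))$. The same holds for $\beta$, so $\iota(\beta,\delta)(|t_\beta|+1)\le CK_\sigma(\beta)$. Two strands with winding numbers $t_z,t_\beta$ cross at least $|t_z-t_\beta|-C$ times in the collar of $\delta$; compare \cite{Min}. This proves the inequality when $z$ crosses $\delta$. The other case follows by continuity.

(iv) Realize everything geodesically in a fixed hyperbolic metric on $S$. Along a subsequence, the transverse measures converge on the interior of $Y$ to that of $\mu$ and to that of a geodesic representative of $z$. Crossings at a nonzero angle persist under this convergence.
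\end{proof}

\subsection{Limits of sequences of curves}
Let $\beta_n$ be curves in $S$ whose sizes in a fixed triangulation tend to infinity. Consider a subsurface $Y\subset S$, regarded as a component of the surface cut along $\Gamma=\partial Y$, and a filling pair $\mu_\pm\in\ML(Y)$. We call $(Y,\mu_-,\mu_+)$ a \emph{limit} of the sequence if, along a subsequence,
\begin{equation}\label{eq:limit}
a_n\res(h_n\alpha)\to\mu_-,\qquad c_n\res(h_n\beta_n)\to\mu_+
\end{equation}
for some curve $\alpha$, some $h_n\in G$, and positive numbers $a_n,c_n$ with $c_n\to0$. The case $Y=S$ is allowed. We call the pair \emph{cobounded} if the Teichm\"uller ray $(e^{-t}\mu_-,e^t\mu_+)$, $t\ge0$, stays over a compact subset of the moduli space of $Y$.

\begin{proposition}\label{prop:limit}
There is a limit for which either the pair is cobounded or $\mu_+$ has a closed leaf.
\end{proposition}
\begin{proof}
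Limits with $Y=S$ exist: take a projective limit $\mu_+$ of the $\beta_n$ and a curve $\alpha$ which fills with it. Choose a limit with $Y$ of least complexity, and suppose that it is not cobounded.

For a sequence of real times $t_k$, let $\phi_k$ be the quadratic differential on $Y$ with foliations $e^{-t_k}\mu_-$ and $e^{t_k}\mu_+$. All the $\phi_k$ have the same area. After applying mapping classes and taking a subsequence, the underlying Riemann surfaces converge in the Deligne--Mumford compactification, and on each component the $\phi_k$ converge to an integrable differential. Suppose that this differential is nonzero on a component $Y'$. Then its two foliations fill $Y'$, the intersection numbers with the curves of $Y'$ converge, and those with $\partial Y'$ tend to zero; compare \cite{Rafi}. A diagonal argument shows that $Y'$ with these foliations is again a limit of $(\beta_n)$.

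Now choose $t_k\to+\infty$ so that the surfaces leave every compact set. By minimality, the limiting differential vanishes on all components. The Laurent expansion in the necks then shows that the area is carried by terms $a\,d\zeta^2/\zeta^2$. Hence $\phi_k$ contains a flat cylinder whose area is bounded below and whose core $\delta_k$ has flat length tending to zero.

For large $k$ we have $\iota(\delta_k,\mu_-)>0$, because the finitely many closed leaves of $\mu_-$ become long as $t\to+\infty$. Replace $t_k$ by the earlier time at which $e^{-t_k}\iota(\delta_k,\mu_-)=1$. Then $e^{t_k}\iota(\delta_k,\mu_+)$ still tends to zero, and the cylinder keeps its area while its circumference tends to one. Its modulus is bounded below and its core is not pinched, so it persists in a component of the new limit. There it is a cylinder of closed leaves of the second foliation.
\end{proof}

\section{Definition of the representations}\label{sec:def}

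Let $\Phi_\la$ be Faddeev's quantum dilogarithm (Appendix~\ref{app}), and put
\[
\varphi_\la=\frac{1}{2\pi\Imun}\frac{\Phi_\la'}{\Phi_\la}.
\]
Let $\la$ be unitary, and fix real values $P=(P_v)$ at the punctures of $\Sigma$. The form $E$ makes the affine subspace of $\bR^\tau$ with these values a symplectic space, of dimension $2d$ say. Let $H(\Sigma;P)\cong L^2(\bR^d)$ be its Schr\"odinger representation, with
\[
2\pi\Imun[x_e,x_k]=E_{ek}.
\]
For the flip at $k$, put $x_k'=-x_k$ and
\[
x_e'=\Phi_\la(x_k)^{-1}(x_e+n_{ke}x_k)\,\Phi_\la(x_k).
\]
This is \eqref{eq:flip} with $\varphi=\varphi_\la$. By the pentagon identity, the operators $x^\sigma_e$ so obtained for a triangulation $\sigma$ do not depend on the sequence of flips leading to it \cite{K1,CF,FKV,FG3}. The rule $U(g)x_e^\tau U(g)^{-1}=x^{g\tau}_{ge}$ defines a projective unitary representation of the pure mapping class group. For $\Sigma=S$ and $P=0$ it is $U_\la$.

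We take Schr\"odinger models which do not depend on $\la$. Between two such models, a flip is the product of $\Phi_\la(x_k)$ and a metaplectic operator. In particular it preserves the Schwartz space.

Choose a Gaussian for each combinatorial type of triangulation. Its translates are coherent states $|z\rangle_\tau$, where $z\in\cM(\Sigma)$ has the given values of $P$. They define an isometry $V_\tau$ by $(V_\tau\psi)(z)={}_\tau\langle z|\psi\rangle$. We call $|V_\tau\psi|^2$ the \emph{density} of $\psi$. For $h\ge0$ put $\Op_\tau(h)=V_\tau^*hV_\tau$, regarded as the quadratic form
\[
\langle\Op_\tau(h)\rangle_\psi=\int h\,|V_\tau\psi|^2\in[0,\infty].
\]
We write $A=B+O(M)$ if the two forms are finite on the same vectors and differ by at most $CM$ on unit vectors.

\begin{lemma}\label{lem:schur}
\begin{enumerate}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}
\item Let $\cF$ be an isometry between two Schr\"odinger representations. Let $\varpi$ be a map from the second phase space to the first which takes Lebesgue measure to a multiple of Lebesgue measure. Suppose that
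\begin{equation}\label{eq:gabor}
|\langle\zeta|\cF|z\rangle|\le C_N(1+|z-\varpi(\zeta)|)^{-N}\qquad\text{for all }N.
\end{equation}
Then $\cF^*\Op(h\circ\varpi)\cF=\Op(h)+O(\Lip h)$.
\item If $\Op,\Op'$ are defined by Gaussians with Wigner functions $\mathcal G,\mathcal G'$, then
\[
\|\Op(h)-\Op'(h)\|\le\sup|h*\mathcal G-h|+\sup|h*\mathcal G'-h|.
\]
\item Suppose that $f_-,f_+\ge0$, that $f_-+f_+\ge c|z|$, and that $\langle\Op f_-\rangle_\xi$ and $\langle\Op f_+\rangle_\eta$ are at most $A$ for unit vectors $\xi,\eta$. If $0\le\chi_R\le1$ equals one on $|z|\le R$, then
\[
|\langle\xi,\eta\rangle-\langle\xi,\Op(\chi_R)\eta\rangle|\le2(2A/cR)^{1/2}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
By monotone convergence we may assume in (i) and (ii) that $h$ is bounded. For (i), let $V,V'$ be the two coherent state transforms and put $\cK=V'\cF V^*$. The difference of the two operators is
\begin{equation}\label{eq:comm}
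\cF^{*}V'^*\bigl((h\circ\varpi)\cK-\cK h\bigr)V .
\end{equation}
The middle factor has the kernel $(h(\varpi\zeta)-h(z))\langle\zeta|\cF|z\rangle$, and Schur's test applies.

For (ii), the operators $\Op(h*\mathcal G')$ and $\Op'(h*\mathcal G)$ are equal, since both have the Weyl symbol $h*\mathcal G*\mathcal G'$.

For (iii), on $|z|>R$ one of $f_\pm$ is at least $cR/2$. Apply the inequalities of Chebyshev and Cauchy--Schwarz on the two resulting sets.
\end{proof}

The function $\varphi_\la(x)-x_+$ is bounded, and so are all derivatives of $\varphi_\la$ of positive order. Integration by parts therefore shows that a flip satisfies \eqref{eq:gabor}, with $\varpi$ the change of coordinates on laminations. Hence, if $\tau,\tau'$ differ by a flip and $h$ is a function on $\cM(\Sigma)$,
\begin{equation}\label{eq:flipest}
\Op_{\tau'}(h)=\Op_\tau(h)+O(\Lip_\tau h).
\end{equation}
The parameters $P$ only translate the linear operators involved. This estimate and those of the next section are therefore uniform in $P$.

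\section{Cutting and length operators}\label{sec:cut}

\subsection{The Dehn twist}
In an annular triangulation, $2\pi\Imun[p,q]=1$, and the operators $w$ commute with $p$ and $q$. The twist acts on the factor $L^2(\bR)$ of the pair $(p,q)$ by
\[
\mathsf D=e^{2\pi\Imun p^2}\Phi_\la(q).
\]
We use the model in which $p$ is diagonal. Put $Q=\la+\la^{-1}$ and $D(u)=\Phi_\la(u-\Imun Q/2)^{-1}$. Let $\Omega$ be the operator with kernel
\[
\Omega(p,P)=\zeta\,e^{2\pi\Imun(p^2-P^2)}e^{\pi Q(p-P)}\,
\frac{D(p-P+\Imun0)\,D(p+P+\Imun0)}{D(2P)},\qquad p,P\in\bR .
\]
The constant $\zeta$ is chosen so that the polar part at $p=P$ is the kernel of the projection $1_{q<0}$. On $L^2(\bR,dP)$ put $\theta=-(2\pi\Imun)^{-1}\partial_P$.

We use the following theorem of Kashaev \cite{K2}; see \cite{TF} for a detailed proof of completeness when $\la$ is real. \emph{The restriction of $\Omega$ to $L^2(\bR_+)$ is unitary onto $L^2(\bR)$, and $\mathsf D\Omega=\Omega e^{2\pi\Imun P^2}$.} The case $|\la|=1$ also follows from the real case by analytic continuation, because the proof of Lemma~\ref{lem:kernel} shows that $\Omega$ is bounded and holomorphic in $\la$ for $\Re\la>0$.

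The quotient $\Omega(p,-P)/\Omega(p,P)$ is a function of $P$ of modulus one. Thus $\cF=2^{-1/2}\Omega^*$ is an isometry, and there is a self-adjoint operator $P_\delta\ge0$ with
\[
\cF\mathsf D=e^{2\pi\Imun P^2}\cF,\qquad\cF P_\delta=|P|\cF .
\]

\begin{lemma}\label{lem:kernel}
The isometry $\cF$ satisfies \eqref{eq:gabor} with the map $\varpi$ of Section~\ref{sec:top}. Moreover, as $k\to+\infty$, we have $\mathsf D^{-k}p\,\mathsf D^k\to P_\delta$ and $\mathsf D^{-k}q\,\mathsf D^k\to-\infty$, in the sense of strong convergence of bounded continuous functions with limits at $\pm\infty$.
\end{lemma}
\begin{proof}
Let $m$ be a smooth function equal to $u_+^2$ for $|u|\ge1$. Write
\[
D(u)=A(u)\exp\bigl(-\pi\Imun m(u)-\pi Qm'(u)/2\bigr).
\]
By Appendix~\ref{app}, $A$ has a simple pole at zero and bounded derivatives away from it, and $1/A$ has bounded derivatives everywhere. The zero of $1/A(2P)$ at $P=0$ permits a decomposition into partial fractions:
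\[
\Omega(p,P)=e^{2\pi\Imun\Theta}\Bigl(a_0+\frac{a_+}{p-P+\Imun0}+\frac{a_-}{p+P+\Imun0}\Bigr),
\]
where
\[
\Theta=p^2-P^2+\tfrac12\bigl(m(2P)-m(p-P)-m(p+P)\bigr).
\]
The amplitudes and all their derivatives are $O(e^{-c(|p|-|P|)_+})$, and $a_\pm$ is supported in $|p\mp P|\le1$. The derivatives of $\Theta$ of order at least two are bounded.

Integrate against a Gaussian wave packet. The first term decays rapidly away from the set $|p|\le|P|$, $(q,\theta)=(-\partial_p\Theta,\partial_P\Theta)$. The Fourier transform of $1/(u+\Imun0)$ is a step function. Hence the other two terms add, over $p=\pm P$, the half-lines issuing from this set in the directions $(-1,\mp1)$ of the $(q,\theta)$-plane. For $P\ge0$ we obtain, up to a bounded distance, the three pieces
\begin{gather*}
p=P,\quad q=\theta\le0;\qquad\qquad |p|\le P,\quad q=\theta=P-p;\\
p=-P,\quad q=4P-\theta\le2P .
\end{gather*}
They form the graph of $\varpi$. The same computation for $P\le0$ gives its other half. This proves \eqref{eq:gabor}.

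For $P$ in a compact subset of $(0,\infty)$, the kernel is the sum of its two polar parts and a Hilbert--Schmidt kernel. Let $f\in C_c^\infty(0,\infty)$. The vectors $e^{2\pi\Imun kP^2}f$ tend weakly to zero and move to $\theta=-\infty$. The first polar part asymptotically preserves them, while the second, which contains a reflection, annihilates them. Thus $\mathsf D^k\Omega f-e^{2\pi\Imun kp^2}f\to0$, which gives the two limits.
\end{proof}

\begin{lemma}\label{lem:twist}
If $\tau$ is annular about $\delta$ and $\sigma=T_\delta^k\tau$, then, uniformly in $k\in\bZ$,
\[
\Op_\sigma(h)=\Op_\tau(h)+O(\Lip_\tau h+\Lip_\sigma h).
\]
\end{lemma}
\begin{proof}
Apply Lemmas~\ref{lem:schur}(i) and~\ref{lem:kernel} in both triangulations. After $\cF$, the twist is the metaplectic operator $e^{2\pi\Imun kP^2}$. Up to the stated error, the two operators therefore come from one function of $(P,\theta,w)$, quantized with two Gaussians which differ by a shear. Convolution with the first Gaussian changes this function by $O(\Lip_\tau h)$, and convolution with the second changes it by $O(\Lip_\sigma h)$. Now apply Lemma~\ref{lem:schur}(ii).
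\end{proof}

\subsection{Cutting}
Consider the operators $w$, add $P_\delta$ to those on $c$ and $c'$, and put $-2P_\delta$ on the folded edges. We obtain coordinates for the triangulation of $\Sigma_\delta$ induced by the annular one, and hence a decomposition
\begin{equation}\label{eq:cut}
H(\Sigma;P)=\int_{\bR_+}^\oplus H(\Sigma_\delta;P,P_\delta,P_\delta)\,dP_\delta .
\end{equation}

\begin{proposition}\label{prop:cut}
The operator $P_\delta$, and the coordinates on the right side of \eqref{eq:cut} in any given triangulation of $\Sigma_\delta$, do not depend on the annular triangulation used to define them.
\end{proposition}
\begin{proof}
Any two annular triangulations are related by first changing everything on one side of $c'$, and then everything on one side of $c$. So fix $c'$, and consider all triangulations of the side which contains $\delta$. Let $(c',r,l)$ denote the triangle on $c'$ in any of them. Collapsing $c'$ to a puncture turns this triangle into an edge. The result is a triangulation of one side of $\Sigma_\delta$, with a distinguished half-edge. Give the collapsed edge the coordinate $x_l+x_r$, keep the other coordinates, and denote the resulting family by $x^\circ$.

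Formula \eqref{eq:flip} shows the following.
\begin{itemize}
\item A flip at an edge other than $l,r$ acts on $x^\circ$ as the flip of the collapsed triangulation. It fixes $x_{c'}$, and adds to $x_r$ a function of one coordinate $x^\circ$.
\item The flip at $r$ only moves the distinguished half-edge. Its linear part fixes $x^\circ$ and $x_{c'}$, and adds one coordinate $x^\circ$ to $x_r$. The flip at $l$ is the inverse operation.
\end{itemize}
Now conjugate by $\mathsf D^k$ and let $k\to+\infty$. In the initial annular triangulation, Lemma~\ref{lem:kernel} says that $x^\circ$ and $x_{c'}$ converge to the cut coordinates, while $x_r\to-\infty$. In particular $\Phi_\la(x_r)\to1$ strongly. By induction along any sequence of flips, $x^\circ$ and $x_{c'}$ converge and $x_r\to-\infty$ in every triangulation. The flips at $l$ and $r$ do not change the limits, and the others act on them as flips of $\Sigma_\delta$. In another annular triangulation these limits are, again by Lemma~\ref{lem:kernel}, its own cut coordinates.
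\end{proof}

It follows that $U(g)P_\delta U(g)^{-1}=P_{g\delta}$. We cut along a multicurve $\Gamma$ by cutting along its components in some order. Two disjoint curves have a triangulation which is annular about both, and cutting along one does not change the pair $(p,q)$ of the other. So the operators $P_\delta$, $\delta\in\Gamma$, commute, and they are the same whether defined before or after the other cuts. We denote this family by $P_\Gamma$.

For a triangulation $\sigma$ of a component $Y$ and a function $f$ on $\cM(Y)$, let $\Op_\sigma(f)$ act on the tensor factor of $Y$ in each fibre over $P_\Gamma$. If $\tau$ is close to $\sigma$, then
\begin{equation}\label{eq:cutest}
\Op_\sigma(f)=\Op_\tau(f\circ\res)+O(\Lip_\sigma f).
\end{equation}
Indeed, consider one cut in an annular triangulation. The function $f\circ\res\circ\varpi$ depends only on $|P|$ and $w$. Quantization in $(P,\theta)$ merely smooths it in $P$, which costs $O(\Lip f)$. So the estimate for one cut follows from Lemmas~\ref{lem:schur} and~\ref{lem:kernel}. In general, alternate it with \eqref{eq:flipest}. The constant is uniform because there are finitely many configurations. The same argument applies with any surface $\Sigma$ in place of $S$.

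\subsection{The uniform estimate}

\begin{theorem}\label{thm:length}
For every unitary $\la$ there is a constant $C$ such that, for all curves $\gamma$ and all triangulations $\tau$ of $S$,
\[
\|\Op_\tau(\iota_\gamma)-2P_\gamma\|\le C|\gamma|_\tau .
\]
\end{theorem}
\begin{proof}
By \eqref{eq:lip}, \eqref{eq:flipest} and Lemma~\ref{lem:twist}, the moves of Lemma~\ref{lem:geom}(i) change $\Op_\tau(\iota_\gamma)$ by $O(|\gamma|_\tau)$. Repeat them until the size of $\gamma$ is bounded. The errors form a geometric series. In the final triangulation, \eqref{eq:cutest} with $\Gamma=\{\gamma\}$ gives $\Op(\iota_\gamma)=2P_\gamma+O(1)$.
\end{proof}

\begin{corollary}\label{cor:rel}
Let $\sigma$ be a triangulation of a component $Y$ of $S_\Gamma$. Let $\beta$ be a curve with $K=K_\sigma(\beta)>0$, and let $\psi$ be a unit vector with $\langle P_\beta\rangle_\psi\le A$.
\begin{enumerate}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}
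\item There is a function $f_\beta\ge0$ on $\cM(Y)$, independent of $\psi$, with
\[
\langle\Op_\sigma f_\beta\rangle_\psi\le C(1+A)K.
\]
If $c_n\res\beta_n\to\mu\in\ML(Y)$, then $c_nf_{\beta_n}\ge\iota_\mu-o(1)|z|_\sigma$.
\item If $\sigma$ is annular about $\delta$ and $m=\iota(\beta,\delta)$, then the mean of
\[
(m|\theta|-CK|P|)_+
\]
in the density of $\cF\psi$ is at most $C(1+A)K$.
\end{enumerate}
\end{corollary}
\begin{proof}
Choose $\tau$ by Lemma~\ref{lem:geom}(ii). Suppose that $f\ge0$ is $O(K)$-Lipschitz and that $f\circ\res\le\iota_\beta$. Then \eqref{eq:cutest} and Theorem~\ref{thm:length} give $\langle\Op_\sigma f\rangle_\psi\le C(1+A)K$. Here we use that $K$ is bounded below, the coordinates of curves being integers.

For (i), take the constant $C$ of \eqref{eq:lip} and put
\[
f_\beta(z)=\inf_{z'\in\ML(S)}\bigl(\iota(z',\beta)+CK|\res z'-z|_\sigma\bigr).
\]
Lemma~\ref{lem:geom}(iv) and \eqref{eq:lip} give $\liminf c_nf_{\beta_n}\ge\iota_\mu$ pointwise. These functions are homogeneous and uniformly Lipschitz, so the stated inequality follows.

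For (ii), take $f=(m|q|-CK\iota_\delta)_+$. Use Lemma~\ref{lem:geom}(iii), and then Lemmas~\ref{lem:schur}(i) and~\ref{lem:kernel}.
\end{proof}

\section{Trapped vectors and continuation in $\la$}\label{sec:trap}

Let $(\mu_-,\mu_+)$ be a cobounded filling pair on a connected surface $Y$. In this section constants may depend on the pair. The mapping class group acts properly on filling pairs. Hence there are triangulations $\sigma_j$, $j\ge0$, with consecutive ones at bounded flip distance, such that
\[
|\mu_+|_{\sigma_j}\le Ce^{-j},\qquad|\mu_-|_{\sigma_j}\le Ce^{j}.
\]
By \eqref{eq:lip} and \eqref{eq:flipest}, the forms $\Op_{\sigma_j}(\iota_{\mu_+})$ on $H(Y;P)$ converge to a closed nonnegative form $\ell(\mu_+)$, and
\begin{equation}\label{eq:ell}
\ell(\mu_+)=\Op_{\sigma_j}(\iota_{\mu_+})+O(e^{-j}).
\end{equation}
We call a vector \emph{trapped} if it lies in the kernel of $\ell(\mu_+)$.

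\begin{proposition}\label{prop:trap}
There is a Borel set of pairs $(\la,P)$, with $\la\in\bA$, which contains only countably many $\la$ for each $P$, and outside which $H(Y;P)$ has no nonzero trapped vector.
\end{proposition}
\begin{proof}
\emph{Step 1: a two-sided problem.} Choose $j_k\to\infty$ such that, after applying mapping classes, the pairs $(e^{-j_k}\mu_-,e^{j_k}\mu_+)$ converge to a filling pair $(\nu_-,\nu_+)$, and each sequence $\sigma_{j_k+j}$ becomes constant. Denote its value by $\sigma'_j$, $j\in\bZ$. These choices do not involve $\la$ or $P$. We have $|\nu_\pm|_{\sigma'_j}\le Ce^{\mp j}$. Define $\ell(\nu_\pm)$ as in \eqref{eq:ell}, letting $j\to\pm\infty$, and put
\[
\mathsf L=\ell(\nu_+)+\ell(\nu_-).
\]
We claim that $\ker\mathsf L\ne0$ if there is a trapped unit vector $\psi$.

Let $\psi'$ be a Schwartz unit vector. For fixed $j$ and large $k$, \eqref{eq:ell} and \eqref{eq:flipest} give
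\begin{align*}
\langle\Op_{\sigma_{j_k+j}}(e^{j_k}\iota_{\mu_+})\rangle_\psi&\le Ce^{-j},\\
\langle\Op_{\sigma_{j_k+j}}(e^{-j_k}\iota_{\mu_-})\rangle_{\psi'}&\le Ce^{j}+C_{\psi'}e^{-j_k}.
\end{align*}
Transport both vectors by the mapping classes above, and take weak limits $\psi_\infty,\psi'_\infty$ along a subsequence. We may choose $\psi_\infty$ first. By Fatou's lemma, $\psi_\infty\in\ker\ell(\nu_+)$ and $\psi_\infty'\in\ker\ell(\nu_-)$. Lemma~\ref{lem:schur}(iii) applies uniformly in $k$, and $\Op(\chi_R)$ is a compact operator when $\chi_R$ has compact support. Hence
\[
\langle\psi_\infty,\psi'_\infty\rangle=\langle\psi,\psi'\rangle,\qquad
\|\psi_\infty-\psi'_\infty\|\le\|\psi-\psi'\|.
\]
Letting $\psi'\to\psi$ shows that $\psi_\infty$ is nonzero and lies in both kernels. This proves the claim. The bottom of the spectrum of $\mathsf L$ is a Borel function of $(\la,P)$, and we take its zero set as the set in the statement.

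\emph{Step 2: analyticity.} Fix $P$, and work in the Schr\"odinger model of $\sigma'_0$. Then
\[
\mathsf L=\Op_{\sigma_0'}(\iota_{\nu_+}+\iota_{\nu_-})+\sum_{j\in\bZ}W_j(\la)^{-1}R_j(\la)W_j(\la).
\]
Here $W_j$ is a product of $O(|j|)$ flips, and $R_j$ is the error term for one step of the sequence $(\sigma'_j)$. The first summand does not depend on $\la$. It has compact resolvent, because $\nu_+$ and $\nu_-$ fill.

For $\Re\la>0$, the quotient $\Phi_\la/\Phi_1$ and its inverse are bounded on $\bR$ together with all their derivatives, and they depend holomorphically on $\la$. Thus flips are bounded invertible operators, are holomorphic in $\la$, and satisfy \eqref{eq:gabor} locally uniformly. Formula \eqref{eq:comm}, with the inverse in place of $\cF^*$, extends $R_j$ holomorphically, with $\|R_j\|\le Ce^{-|j|}$ locally uniformly in $\la$.

For unitary $\la$, a flip and its inverse have norm one. On a small complex neighbourhood of the unitary parameters we therefore have $\|W_j^{\pm1}\|\le Ce^{|j|/3}$, and the series converges in norm. The set of unitary parameters is connected. By the analytic Fredholm theorem, either $\mathsf L$ has a kernel for all unitary $\la$, or it has one only on a discrete set.

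\emph{Step 3: small real $\la$.} Put $\varphi^{\rm cl}(x)=(2\pi\la)^{-1}\log(1+e^{2\pi\la x})$. By Appendix~\ref{app}, $\varphi_\la-\varphi^{\rm cl}$ and all derivatives of $\varphi_\la$ of positive order are bounded uniformly for $0<\la\le1$. So a flip satisfies \eqref{eq:gabor}, with constants independent of $\la$, if we take for $\varpi$ the map \eqref{eq:flip} with $\varphi=\varphi^{\rm cl}$.

The functions $h_\pm(x)=L_{\nu_\pm}(2\pi\la x)/(2\pi\la)$ are invariant under these changes of coordinates. By \eqref{eq:lip}, in $\sigma'_j$ they have Lipschitz constants $O(e^{\mp j})$, and they differ from $\iota_{\nu_\pm}$ by $O(e^{\mp j}/\la)$. Summing the errors of Lemma~\ref{lem:schur}(i) and letting $j\to\pm\infty$, we obtain
\[
\mathsf L\ge\Op_{\sigma'_0}(h_++h_-)-C\ge\frac{\inf(L_{\nu_+}+L_{\nu_-})}{2\pi\la}-C,
\]
with $C$ independent of $\la$. The function $L_{\nu_+}+L_{\nu_-}$ on $\bR^{\sigma'_0}$ is positive and continuous, and it is proper by \eqref{eq:lip}. Its infimum is thus positive. Hence $\mathsf L$ is invertible for small $\la$, and the second alternative of Step~2 holds.
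\end{proof}

\section{Proof of Theorem~\ref{thm:mixing}}\label{sec:mix}

Let $(g_n)$ be a sequence of distinct elements of $G$. For some curve $\beta$ of a finite filling system, the sizes of $g_n\beta$ tend to infinity along a subsequence. Pass to a further subsequence realizing a limit $(Y,\mu_-,\mu_+)$ as in Proposition~\ref{prop:limit}. This choice does not depend on $\la$.

Fix $\la\in\bA$ and Schwartz unit vectors $\xi,\eta$. With the notation of \eqref{eq:limit}, put
\[
\xi_n=U_\la(h_n)\xi,\qquad\eta_n=U_\la(h_ng_n)\eta,\qquad\beta_n=h_ng_n\beta .
\]
We must show that $\langle\xi_n,\eta_n\rangle\to0$ for $\la$ outside a null set which does not depend on $\xi,\eta$. For this purpose we may pass to subsequences freely. By Theorem~\ref{thm:length}, $\langle P_{\beta_n}\rangle_{\eta_n}$ is a finite constant, and so is $\langle P_{h_n\gamma}\rangle_{\xi_n}$ for every curve $\gamma$. Constants may now depend on $\xi,\eta$ and on the limit.

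\subsection{Localization}
Let $\sigma$ be a triangulation of $Y$. Corollary~\ref{cor:rel}(i) gives nonnegative functions $f_n^\pm\ge\iota_{\mu_\pm}-o(1)|z|_\sigma$ with
\begin{equation}\label{eq:loc}
\limsup\langle\Op_\sigma f^+_n\rangle_{\eta_n}\le C|\mu_+|_\sigma,\qquad
\limsup\langle\Op_\sigma f^-_n\rangle_{\xi_n}\le C|\mu_-|_\sigma ,
\end{equation}
where $C$ does not depend on $\sigma$. Since $\mu_-$ and $\mu_+$ fill $Y$, Lemma~\ref{lem:schur}(iii) applies. It reduces the theorem to proving
\begin{equation}\label{eq:goal}
\langle\xi_n,\Op_\sigma(\chi)\eta_n\rangle\to0
\end{equation}
for one $\sigma$ and every continuous, compactly supported $\chi\colon\cM(Y)\to[0,1]$.

\subsection{The lengths of the cutting curves}

\begin{lemma}\label{lem:ac}
For any multicurve $\Gamma$, every vague limit of the spectral measures of $P_\Gamma$ in the vectors $\xi_n$ is absolutely continuous on $\bR_+^\Gamma$.
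\end{lemma}
\begin{proof}
We use induction on $|\Gamma|$. Along a subsequence, there is a curve $\gamma$ of a fixed filling system such that $h_n\gamma$ crosses $\Gamma$, and one component $\delta\in\Gamma$ maximizes $m_n=\iota(h_n\gamma,\delta)$. Cut first along $\Gamma\setminus\delta$. The construction in Lemma~\ref{lem:geom}(ii) gives an annular triangulation $\sigma_n$ of the component containing $\delta$ with $K_{\sigma_n}(h_n\gamma)\le Cm_n$. Let $\cF_n$ be the corresponding transform. By Corollary~\ref{cor:rel}(ii), the mean of $(|\theta|-C|P|)_+$ in the density of $\cF_n\xi_n$ is bounded.

Thus, for $u\in C_c^\infty(\bR)$, the vectors $u(P)\cF_n\xi_n$ can be approximated, uniformly in $n$, by vectors with bounded spectrum in $\theta$. They are therefore equicontinuous in norm under translation of $P$. These translations commute with $P_{\Gamma\setminus\delta}$, and $|P|$ corresponds to $P_\delta$. Consequently, locally in $P_\delta>0$, the limit measure is continuous in total variation under translation of $P_\delta$, and it has no mass at $P_\delta=0$. It is then absolutely continuous with respect to the product of Lebesgue measure and its own marginal in $P_{\Gamma\setminus\delta}$. That marginal is dominated by a vague limit for $\Gamma\setminus\delta$, which is absolutely continuous by induction.
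\end{proof}

\subsection{The cobounded case}
Let $\Gamma=\partial Y$. By Proposition~\ref{prop:trap} and Fubini's theorem, for almost every $\la\in\bA$ there is a Lebesgue null set $\mathcal N\subset\bR_+^\Gamma$ outside which the Hilbert space of $Y$ has no nonzero trapped vector. If $\Gamma$ is empty, this means that there is no such vector at all. Fix such a $\la$.

The vectors $\eta_n$ define positive functionals on the algebra of compact operator valued functions on $\bR_+^\Gamma$ which are continuous and vanish at infinity. This algebra contains $\Op_{\sigma_j}(h)$ for continuous, compactly supported $h$. Take a weak-$*$ limit of the functionals, and write it as
\[
A\longmapsto\int\Tr\bigl(\rho_PA(P)\bigr)\,dm(P),
\]
with density matrices $\rho_P$ and a finite measure $m$. By \eqref{eq:loc} and monotone convergence,
\[
\int\Tr\bigl(\rho_P\Op_{\sigma_j}(\iota_{\mu_+})\bigr)\,dm(P)\le Ce^{-j}\qquad(j\ge0).
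\]
By \eqref{eq:ell}, the range of $\rho_P$ consists of trapped vectors for $m$-almost every $P$. Hence $m$ is carried by $\mathcal N$.

On the other hand, by Lemma~\ref{lem:ac} the corresponding limit for $\xi_n$ gives $\mathcal N$ no mass. For every continuous $u\colon\bR_+^\Gamma\to[0,1]$,
\[
|\langle\xi_n,\Op_\sigma(\chi)\eta_n\rangle|\le
\langle u\Op_\sigma(\chi)\rangle_{\xi_n}^{1/2}+\langle(1-u)\Op_\sigma(\chi)\rangle_{\eta_n}^{1/2}.
\]
The two limit measures are mutually singular, so $u$ can be chosen to make both terms arbitrarily small in the limit. This proves \eqref{eq:goal}.

\subsection{The case of a closed leaf}
Here no $\la$ has to be excluded. Let $\delta$ be a closed leaf of $\mu_+$, of weight $t$, and put $\xi_n'=\Op_\sigma(\chi)\xi_n$. The mean of $|z|_\sigma$ in the density of $\xi_n'$ is bounded. Cut $Y$ along the other closed leaves, and let $Y'$ be the component containing $\delta$. The restriction of $\mu_+$ to $Y'$ is $t\delta+\mu'$, where $\mu'$ has no closed leaves.

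Let $\sigma'$ be any fixed triangulation of $Y'$ which is annular about $\delta$. By \eqref{eq:flipest}, \eqref{eq:cutest} and Lemma~\ref{lem:kernel}, the mean of $|P|+|\theta|$ in the density of $\cF\xi'_n$ is bounded. A bound on $\theta$ prevents concentration in $P$. So, given $\epsilon_0>0$, there are $0<p_0<p_1$ such that the spectral measure of $P_\delta$ in each $\xi_n'$ gives mass at most $\epsilon_0$ to the complement of $[p_0,p_1]$. By Proposition~\ref{prop:cut}, this last statement does not involve $\sigma'$.

Given $\epsilon>0$, now choose $\sigma'$ with $|\mu'|_{\sigma'}\le\epsilon$. This is possible: triangulate the two sides of $\delta$ so that $\mu'$ is small, and make the new punctures univalent by a bounded number of flips. Put $m_n=\iota(\beta_n,\delta)$. By \eqref{eq:untwist} there are triangulations $\sigma_n'$, obtained from $\sigma'$ by $k_n$ twists, with
\[
c_nm_n|k_n|\to t,\qquad\limsup c_nK_{\sigma'_n}(\beta_n)\le\epsilon .
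\]
In particular $|k_n|\to\infty$. Let $\cF_n$ be the transform for $\sigma_n'$. It equals $e^{\pm2\pi\Imun k_nP^2}\cF$, and this factor adds $\mp2k_nP$ to $\theta$. Hence there is an $R$, depending only on $p_1$ and $\epsilon_0$, such that the density of $\cF_n\xi'_n$ has mass $O(\epsilon_0)+o(1)$ outside
\[
Z_n=\{|\theta|\ge p_0|k_n|,\ |P|\le R\}.
\]
On $Z_n$, for large $n$,
\[
c_n\bigl(m_n|\theta|-CK_{\sigma'_n}(\beta_n)|P|\bigr)\ge tp_0/2-2C\epsilon R .
\]
For small $\epsilon$, Corollary~\ref{cor:rel}(ii) therefore shows that the density of $\cF_n\eta_n$ has mass $O(\epsilon/p_0)$ on $Z_n$. By the Cauchy--Schwarz inequality,
\[
\limsup|\langle\xi'_n,\eta_n\rangle|\le C\bigl(\epsilon_0^{1/2}+(\epsilon/p_0)^{1/2}\bigr).
\]
Letting $\epsilon\to0$ and then $\epsilon_0\to0$ proves \eqref{eq:goal}.

This establishes the first assertion of Theorem~\ref{thm:mixing}. By dominated convergence, every sequence of distinct elements has a subsequence along which $\Pi(g_n)\to0$ weakly. Thus $\Pi$ is mixing.\qed

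\section{The limit $\la\to\Imun$ and the Haagerup property}\label{sec:limit}

Let $S$ have $N\ge5$ punctures, and write $\la=\epsilon+\Imun\kappa$ with $\kappa^2=1-\epsilon^2$. In this section we use only simplicial triangulations. Every element of $G$ is realized by a sequence of flips among these. Indeed, represent the element by a generic loop of configurations of $N$ points on the round sphere, and follow the boundary of their convex hull.

\subsection{The complex phase space}
The coordinates $X\in(\bC^\times)^\tau$ parametrize generic framed $PGL_2(\bC)$-local systems \cite{FG2}. A flip acts on them by
\begin{equation}\label{eq:cflip}
X_k'=X_k^{-1},\qquad X'_e=X_eX_k^{n_{ke}}(1+X_k)^{E_{ek}} .
\end{equation}
Define a sign $\varsigma\colon\bZ^\tau\to\{\pm1\}$ by
\[
\varsigma(e)=-1\quad\text{for edges }e,\qquad
\varsigma(v+v')=(-1)^{E(v,v')}\varsigma(v)\varsigma(v').
\]
The radical of $E$ in $\bZ^\tau$ is generated by the sums of the edges at the punctures, on which $\varsigma=1$, and by the sum of all edges, on which $\varsigma=(-1)^N$. Let $\mathcal T_\tau$ be the set on which $X^v=\varsigma(v)$ for all $v$ in the radical. It is a coset of a complex torus, and the maps \eqref{eq:cflip} preserve its Haar measure. Thus $G$ acts unitarily on $L^2(\mathcal T_\tau)$.

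\begin{lemma}\label{lem:koopman}
This representation has almost invariant vectors.
\end{lemma}
\begin{proof}
Fix distinct points $p_1,\dots,p_N\in\bC$, and consider the trivial local system with these framings. For an edge $e=13$ with adjacent triangles $123$ and $134$, its coordinate is
\[
X_e=-\frac{p_1-p_2}{p_2-p_3}\cdot\frac{p_3-p_4}{p_4-p_1}.
\]
The product of these numbers around a puncture is $1$. Their product over all $3N-6$ edges is $(-1)^N$, because the three fractions belonging to each triangle cancel. So this point lies in $\mathcal T_\tau$. In a simplicial triangulation the four vertices of a flip are distinct. Hence all our flips are holomorphic near the point, and $G$ fixes it.

An element of $G$ sends each peripheral generator of $\pi_1(S)$ to a conjugate by some element $\gamma_i$. It moves the framing $p_i$ by the holonomy of $\gamma_i$. To first order at the trivial local system, the holonomy is a homomorphism $\dot\rho\colon H_1(S)\to\mathfrak{sl}_2$, which $G$ fixes. The variation $\dot p_i$ changes by a term linear in $\dot\rho$. So, in suitable local coordinates $(u,v)$ on $\mathcal T_\tau$, the derivative of every $g\in G$ has the form $(u,v)\mapsto(u+A_gv,v)$.

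Take a bump function $f$, and normalize $f(u/r,v/(rs))$ in $L^2$. These vectors become almost invariant if we let first $r\to0$ and then $s\to0$.
\end{proof}

\subsection{Passage to the limit}
Let $\Lambda$ be the quotient of $\bZ^\tau$ by the radical. Its elements are linear functions $v\cdot x$ on the real phase space $\{P=0\}$, which has dimension $2d$. On $\mathcal T_\tau$ put
\[
r=(2\pi)^{-1}\log|X|,\qquad e_v=\varsigma(v)X^v/|X^v|\quad(v\in\Lambda).
\]
A \emph{test function} is a finite sum $f=\sum_vf_v(r)e_v$ with Schwartz coefficients. Let $J^\tau_\la f$ be the operator whose Weyl symbol in the coordinates of $\tau$ is
\[
\epsilon^d\sum_vf_v(\epsilon x)\,e^{2\pi\Imun\kappa\,v\cdot x}.
\]
The Hilbert--Schmidt norm of an operator is the $L^2$-norm of its Weyl symbol. With Haar measure suitably normalized, it follows that $\|J_\la^\tau f\|_2\to\|f\|$ as $\epsilon\to0$.

\begin{lemma}\label{lem:egorov}
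Let $\tau,\tau'$ differ by a flip, and identify $L^2(\mathcal T_\tau)$ with $L^2(\mathcal T_{\tau'})$ by \eqref{eq:cflip}. For test functions $f$ on $\mathcal T_\tau$ and $f'$ on $\mathcal T_{\tau'}$,
\[
\langle J^\tau_\la f,J_\la^{\tau'}f'\rangle\to\langle f,f'\rangle\qquad(\epsilon\to0).
\]
\end{lemma}
\begin{proof}
The linear part of the flip preserves $E$ and $\varsigma$. It acts on symbols by the linear substitution which corresponds to the monomial part of \eqref{eq:cflip}. It remains to compare conjugation by $\Phi_\la(x_k)$ with the factors $(1+X_k)^{E_{ek}}$.

Take the Fourier transform of a symbol along the Hamiltonian flow of $x_k$. On the mode of frequency $t$, conjugation by $\Phi_\la(x_k)$ is multiplication by
\[
M=\Phi_\la(x_k+t/2)/\Phi_\la(x_k-t/2),
\]
a function of modulus one. The term indexed by $v$ has the frequencies $t=\kappa m+\epsilon a$, where $m=E(v,k)\in\bZ$ and $a\in\bR$ is the frequency of $f_v$. On the corresponding mode, the classical map is multiplication by $\chi_{m,a}(1+X_k)$, where
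\[
\chi_{m,a}(y)=(y/|y|)^m|y|^{\Imun a}.
\]

Put $\omega=e^{\pi\Imun\la^2}$ and $Z=e^{2\pi\la x_k}$. For $|Z|<1$ and small $\epsilon$, the product formula \eqref{eq:prod} gives
\[
\log M=-2\Imun\Im\sum_{j\ge1}\frac{(-\omega Z)^j\,2\sinh(\pi\la tj)}{j(1-\omega^{2j})}.
\]
As $\epsilon\to0$, we have $-\omega\to1$, and for each $j$,
\[
1-\omega^{2j}\sim4\pi\epsilon j,\qquad
2\sinh(\pi\la tj)=(-1)^{mj}\,2\pi\epsilon j(m+\Imun a)+O(\epsilon^2).
\]
The series is dominated, since $|1-\omega^{2j}|\ge c\min(\epsilon j,1)$. Hence
\[
M-\chi_{m,a}\bigl(1-(-1)^mZ\bigr)\to0,
\]
locally uniformly in $a$ and in $0<|Z|<1$. The inversion relation gives the same conclusion for $|Z|>1$.

Since $e_{v+jk}=(-1)^{j(m+1)}e_v\,(X_k/|X_k|)^j$, the variable $-(-1)^mZ$ in the symbol corresponds to $X_k$ on $\mathcal T_\tau$. So the two multipliers agree in the limit.

Finally, compute the inner product by Plancherel's formula along the flow. Terms with different values of $m$ become orthogonal. In the other terms we may replace $M$ by its limit, because it is bounded and the set $|Z|=1$ has measure zero. The integrand is then a rapidly decreasing function of $a$ and $\epsilon x$, and a periodic function of $\kappa x$, which is continuous almost everywhere. Averaging over the periods gives the Haar integral $\langle f,f'\rangle$.
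\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:almost}]
Since norms converge as well, Lemma~\ref{lem:egorov} gives
\[
\|J_\la^\tau f-J^{\tau'}_\la f'\|_2\to\|f-f'\|.
\]
Test functions are dense. By the triangle inequality, the same statement holds for triangulations joined by any sequence of our flips. Taking $\tau'=g\tau$, we get
\[
\|U_\la(g)(J_\la^\tau f)U_\la(g)^{-1}-J_\la^\tau f\|_2\to\|f\circ g^{-1}-f\|.
\]
Given a finite subset of $G$, choose by Lemma~\ref{lem:koopman} a test function $f$ of norm one for which the right side is small on this subset. Restrict the continuous field $\la\mapsto J^\tau_\la f$ to a short arc ending at $\Imun$, and normalize. The result is a unit vector for $\Pi$ which is almost invariant under the given subset.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorems~\ref{thm:mixing} and~\ref{thm:almost}, the pure mapping class group of a sphere with $N\ge5$ punctures has the Haagerup property. For $N\le4$ this group is free or trivial.

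The property passes to subgroups, direct products, overgroups of finite index, and extensions with finite kernel \cite{CCJJV}. The pure braid group on $n\ge2$ strands is the product of $\bZ$ and the pure mapping class group of the sphere with $n+1$ punctures. This gives the assertions for braid groups and for punctured spheres. The mapping class group of genus two is an extension, with kernel $\bZ/2\bZ$, of that of the sphere with six punctures \cite{BH}. Finally, the quotient of $B_4$ by its centre has finite index in the mapping class group of the sphere with five punctures, and it is isomorphic to a subgroup of index two in $\operatorname{Aut}(F_2)$ \cite{DFG}.
\end{proof}

\appendix
\section{Faddeev's quantum dilogarithm}\label{app}

We collect the properties used above; see \cite{FKV} and \cite[Appendix~B]{AK2}. For $\Re\la>0$ and $Q=\la+\la^{-1}$, the formula
\[
\Phi_\la(x)=\exp\int_{\bR+\Imun0}\frac{e^{-2\Imun xy}\,dy}{4y\sinh(\la y)\sinh(y/\la)},\qquad|\Im x|<\Re Q/2,
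\]
defines a function which extends meromorphically to $\bC$. Its zeros are the points $-\Imun(Q/2+m\la+n\la^{-1})$ with integers $m,n\ge0$, and its poles are the opposite points. For unitary $\la$ it has modulus one on $\bR$. It satisfies the inversion relation
\[
\Phi_\la(x)\Phi_\la(-x)=\Phi_\la(0)^2e^{\pi\Imun x^2}.
\]
Shifting the contour upwards, and using the functional equations, shows that $\Phi_\la(x)\to1$ exponentially as $\Re x\to-\infty$ in any horizontal strip, locally uniformly in $\la$. With the inversion relation and Cauchy's estimates, this gives the bounds on $\varphi_\la$, on $A$, and on $\Phi_\la/\Phi_1$ used in Sections~\ref{sec:def}--\ref{sec:trap}.

For $\la\in\bA$ and real $x$, put $\omega=e^{\pi\Imun\la^2}$, so that $|\omega|<1$. Then
\begin{equation}\label{eq:prod}
\Phi_\la(x)=\frac{F(x)}{\overline{F(x)}},\qquad F(x)=\prod_{j\ge0}\bigl(1+\omega^{2j+1}e^{2\pi\la x}\bigr).
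\end{equation}

For real $\la$, differentiating the defining integral shows that the Fourier transform of $\varphi_\la''$ is
\[
\frac{\la t/2}{\sinh(\la t/2)}\cdot\frac{t/(2\la)}{\sinh(t/(2\la))}.
\]
Each factor is the characteristic function of a logistic distribution. Hence $\varphi_\la$ is the convolution of $(2\pi\la)^{-1}\log(1+e^{2\pi\la x})$ with a centred probability density of variance $\la^2/12$. This gives the uniform bounds in Step~3 of Proposition~\ref{prop:trap}.

\end{document}
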